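\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\reg}{\mathrm{Reg}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\lsc}{\mathrm{lsc}}
\newcommand{\cvx}{\mathrm{c}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\|#1\|}

\title{Proximal Regret in Self-Play: Constant Individual Regret\\ in Convex Games and the Limits of Acceleration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
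\maketitle

\begin{abstract}
Cai, Daskalakis, Luo, Wei and Zheng showed that Online Gradient Descent has $O(\sqrt T)$ proximal regret with respect to all lower semi-continuous functions. We ask what more can be achieved when the other players are also learning. Our main result is a variant of gradient descent that keeps their guarantee against every adversary, up to a factor $\log^2T$, and has \emph{constant} individual regret in self-play in every smooth convex game. The constant bound holds for external regret and for proximal regret with respect to strongly convex functions. The previous bound for external regret in these games was $O(\log T)$.

We then prove lower bounds for all learning dynamics with gradient feedback in high dimension. The product of the external regret and the proximal regret for convex functions is $\tilde\Omega(\sqrt T)$, and this trade-off is tight. Hence our algorithm is optimal up to logarithmic factors, and the minimax self-play rate for convex functions is $\tilde\Theta(T^{1/4})$. For nonconvex functions no dynamics beat $\tilde\Omega(T^{1/3})$.
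\end{abstract}

\section{Introduction}
When the players of a repeated game have small regret, their empirical play is close to an equilibrium. The deviations in the definition of regret determine which equilibrium is reached, and the growth of the regret determines how fast. A long line of work seeks richer deviations, and another seeks slower growth in \emph{self-play}, where all players follow the prescribed algorithm.

Cai et al.~\cite{CDLWZ} contributed to both. They introduced \emph{proximal regret}, in which a player who chose $x$ is compared with $\prox_f(x)$. Their main theorem states that Online Gradient Descent (GD)~\cite{Zin03} has $O(\sqrt T)$ proximal regret for all lower semi-continuous $f$ at once. For self-play they turned to Optimistic Gradient Descent (OG)~\cite{RS13}, and proved an $O(T^{1/4})$ bound for convex $f$. They asked whether OG also handles nonconvex $f$. They further observed that a stronger bound for convex $f$ would yield constant individual external regret in general convex games.

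Constant individual regret was recently obtained for finite games~\cite{LFO26,ALM26,SP26,HL26}. For general convex games, to our knowledge, the best bound remains $O(\log T)$~\cite{FAL22}, and it comes with no proximal guarantee.

\medskip\noindent\hspace{.1in}
\begin{minipage}{0.95\textwidth}
\textbf{Motivating Questions:} Can one algorithm combine the proximal guarantee of GD with constant individual regret in general convex games? Can proximal regret itself be constant in self-play?
\end{minipage}

\subsection{Our Results}
We answer the first question affirmatively, up to logarithmic factors.

\medskip\noindent\hspace{.1in}
\begin{minipage}{0.95\textwidth}
\textbf{Main Result.} \emph{Paced Gradient Descent}, which uses one gradient and one projection per round, has $O(\sqrt T\log^2T)$ proximal regret for all lower semi-continuous functions against every adversary. In self-play in any smooth convex game, each player has $O(1)$ proximal regret for strongly convex functions, and in particular $O(1)$ external regret. The bounds hold at all times and do not depend on the dimension (Theorem~\ref{thm:main}).
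\end{minipage}
\medskip

For strongly convex functions, \cite[Theorem 5]{CDLWZ} bounds only the sum of the players' regrets by a constant. Our bound holds for each player.

For convex functions the answer to the second question is negative. Let $R_\ext$, $R_\cvx$ and $R_\lsc$ be the worst-case self-play regrets of arbitrary dynamics for constant deviations, convex functions and all lower semi-continuous functions. Theorem~\ref{thm:lower} shows that
\[
R_\ext\, R_\cvx=\tilde\Omega(\sqrt T)\qquad\text{and}\qquad R_\lsc\, R_\cvx^2=\tilde\Omega(T),
\]
where tildes hide logarithmic factors. There are three consequences.
\begin{itemize}
\item \textbf{The main result is nearly optimal.} Constant external regret forces proximal regret $\tilde\Omega(\sqrt T)$, even in self-play and even for convex functions.
\item \textbf{The exponent for convex functions is $1/4$.} No dynamics improve the bound of OG by more than a factor $O(\sqrt{\log T})$.
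\item \textbf{Nonconvex functions are strictly harder.} We always have $R_\lsc=\tilde\Omega(T^{1/3})$, so no algorithm extends the $T^{1/4}$ bound to them.
\end{itemize}

\begin{table}[t]
\centering\small
\begin{tabular}{lccc}
\toprule
& Adversarial, all l.s.c.\ $f$ & Self-play, external & Self-play, convex $f$\\
\midrule
GD \cite{CDLWZ} & $O(\sqrt T)$ & $O(\sqrt T)$ & $O(\sqrt T)$\\
OG \cite{CDLWZ} & $\Omega(T)$ (Proposition~\ref{prop:og}) & $O(T^{1/4})$ & $O(T^{1/4})$\\
Lifted OFTRL \cite{FAL22} & -- & $O(\log T)$ & --\\
Theorem~\ref{thm:main} & $O(\sqrt T\log^2T)$ & $O(1)$ & $O(\sqrt T\log^2T)$\\
Theorem~\ref{thm:tradeoff}, $1\le R\le T^{1/4}$ & -- & $\tilde O(R)$ & $\tilde O(\sqrt T/R)$\\
\bottomrule
\end{tabular}
\caption{Dependence of individual regret on $T$. By Theorem~\ref{thm:lower}, worst-case bounds in the last two columns that are independent of the dimension have product $\tilde\Omega(\sqrt T)$.}
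\end{table}

\paragraph{Analysis overview.}
An optimistic learner earns negative regret in proportion to its squared movement, and more optimism earns more. Our learner spends these earnings on halving its step size. Because its optimism grows, each halving needs less movement than the last, and the total squared movement is bounded by a constant. In self-play this bounds everyone's gradient variation, and hence everyone's regret. The optimism grows only polylogarithmically, so the Moreau envelope argument of \cite{CDLWZ} still applies.

For the lower bounds we hide a chain of $N$ directions in a game. Until the chain is found, a convex proximal deviation gains about $1/N$ in every round. Finding each direction requires a move of constant length, and these moves expose the players to gradients that they cannot predict.

\subsection{Extensions and Discussions}
\paragraph{The whole trade-off.}
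A second schedule for the same algorithm attains every point of the curve $R_\ext R_\cvx=\tilde\Theta(\sqrt T)$ with $1\le R_\ext\le T^{1/4}$ (Theorem~\ref{thm:tradeoff}).

\paragraph{Optimistic Gradient Descent.}
With a fixed small step size, OG has linear proximal regret for a nonconvex function on an interval (Proposition~\ref{prop:og}). For such step sizes this settles the question in \cite[Remark 6]{CDLWZ}.

\paragraph{What we do not prove.}
Our adversarial bound exceeds that of GD by a factor $\log^2T$, and we do not know whether some loss is necessary. For all lower semi-continuous functions, the self-play rate $\sqrt T$ is nearly optimal if either $R_\ext=\tilde O(1)$ or $R_\cvx=\tilde O(T^{1/4})$. Without such a condition we only place the exponent in $[1/3,1/2]$. Finally, our hard games have dimension $\tilde O(T)$, so they do not exclude bounds such as $\mathrm{poly}(d)\log T$.

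\subsection{Additional Related Works}
Ahunbay~\cite{Ahu24} and Soleymani, Farina and Jaillet~\cite{SFJ26} characterize the smooth deviations controlled by GD as those whose displacement is a gradient field. Their regret bounds are of order $\sqrt T$. Pollatos and Marchesi~\cite{PM26} obtain faster self-play rates for linear deviations in polyhedral games, with polynomial dependence on the size of the game.

Several ingredients of our algorithm are known. With unit optimism, the update is the forward-reflected-backward step of Malitsky and Tam~\cite{MT20}. Separate weights for the gradient and the optimistic correction appear in~\cite{MOP20,HACM22}. That movement causes negative regret was shown in~\cite{AFPS22}. Slowing down a player whose regret is negative is the principle behind~\cite{FAL22,SPF25,HL26}. Falling back on a robust algorithm is standard~\cite{SALS15,DFG21}. Our additions are the growing optimism, the resulting bound on movement, and the analysis for proximal deviations.

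Recent lower bounds in self-play are logarithmic in the number of actions~\cite{Tsu26} or concern a particular algorithm~\cite{DEEK26}. Hiding a chain by a random rotation is a technique from oracle complexity~\cite{NY83,CDHS20}.

\section{Preliminary}
Unmarked norms are Euclidean, and $C,c>0$ denote absolute constants that may change from line to line. The set $\X\subseteq\R^d$ is compact and convex with diameter at most $D$, and $\Pi_\X$ is the projection onto it. Let $\F_\lsc$ be the proper lower semi-continuous functions $f:\X\to(-\infty,+\infty]$. Let $\F_\cvx$ be the convex ones, and $\F_\alpha$ those for which $f-\frac\alpha2\nm\cdot^2$ is convex.

\paragraph{Proximal Operators and the Moreau Envelope}
The Moreau envelope of $f$ is
\[
M_f(x)=\min_{y\in\X}\Big\{f(y)+\tfrac12\nm{y-x}^2\Big\},
\]
and $\prox_f$ is any map that selects a minimizer. We use two known facts.

\begin{fact}[{\cite[Lemma 1 and the proof of Theorem 1]{CDLWZ}}]\label{fact:env}
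Let $f\in\F_\lsc$, $x,x'\in\X$ and $y=\prox_f(x)$. Then $\frac12\nm{x-y}^2-\frac12\nm{x'-y}^2\le M_f(x)-M_f(x')$. The values of $M_f$ on $\X$ lie in an interval of length $D^2/2$. Consequently, for points $x^t\in\X$ and non-increasing $\gamma_t>0$,
\[
\sum_{t=1}^T\frac{M_f(x^t)-M_f(x^{t+1})}{\gamma_t}\le\frac{D^2}{2\gamma_T}.
\]
\end{fact}

\begin{fact}[Moreau~\cite{Mor65}]\label{fact:moreau}
If $f\in\F_\cvx$, then $M_f$ is convex on $\R^d$, and its gradient $\mathrm{Id}-\prox_f$ is $1$-Lipschitz. If $f\in\F_\alpha$, then $M_f$ is $\frac\alpha{1+\alpha}$-strongly convex. Conversely, suppose that $M$ is convex on $\R^d$ with $1$-Lipschitz gradient and that $\mathrm{Id}-\nabla M$ maps $\X$ into $\X$. Then this map is $\prox_f$ for some $f\in\F_\cvx$.
\end{fact}
For the converse, take $f=\psi^*-\frac12\nm\cdot^2$ restricted to $\X$, where $\psi=\frac12\nm\cdot^2-M$.

\paragraph{Online Learning and Regret}
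In round $t$ the learner plays $x^t\in\X$, incurs a convex loss $\ell^t(x^t)$, and observes $g^t=\nabla\ell^t(x^t)$, where $\nm{g^t}\le G$. We put $g^0=0$ and $P^T=\sum_{t=1}^T\nm{g^t-g^{t-1}}^2$. The proximal regret for a class $\F$ is
\[
\reg^T_\F=\sup_{f\in\F}\ \sup_{\prox_f}\ \sum_{t=1}^T\big(\ell^t(x^t)-\ell^t(\prox_f(x^t))\big).
\]
The indicator of a point lies in every $\F_\alpha$ and has a constant proximal operator. Hence
\[
\reg^T_\ext\le\reg^T_{\F_\alpha}\le\reg^T_{\F_\cvx}\le\reg^T_{\F_\lsc}.
\]
Taking $f=0$ shows that $\reg^T_{\F_\cvx}\ge0$. We prove our upper bounds for the linearized regret $\sum_t\ip{g^t}{x^t-\prox_f(x^t)}$, which is larger, and our lower bounds for the regret itself.

\paragraph{Smooth Convex Games}
Each of $n$ players has a compact convex strategy set $\X_i$ of diameter at most $D$. Player $i$ has a continuously differentiable loss $\ell_i:\prod_j\X_j\to[0,1]$ that is convex in $x_i$. We assume that $\nm{\nabla\ell_i}\le G$ and that $\nabla_{x_i}\ell_i$ is $L$-Lipschitz in the joint profile. In round $t$, player $i$ faces the loss $\ell_i(\cdot,x^t_{-i})$. Its gradient variation therefore satisfies
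\begin{equation}\label{eq:variation}
P_i^T\le G^2+L^2\sum_{j=1}^n\sum_{t=1}^{T-1}\nm{x_j^{t+1}-x_j^t}^2.
\end{equation}

\section{Paced Gradient Descent: Proximal Regret with Constant Regret in Games}
Algorithm~\ref{alg} runs in epochs. Epoch $k$ has step size $\eta_k$ and optimism $\theta_k$, and it is \emph{completed} once the squared movement within it reaches $E_k$. We call round $t$ \emph{paced} if $P^t\le\bar P$. The paced rounds form an initial segment of time, and the remaining rounds use GD.

\begin{algorithm}[ht]
\caption{Paced Gradient Descent}\label{alg}
\KwIn{schedule $(\eta_k,\theta_k,E_k)_{k\ge1}$, variation budget $\bar P$}
Choose any $x^1\in\X$, and set $k=1$, $S=0$\;
\For{$t=1,2,\ldots$}{
play $x^t$ and observe $g^t$\;
\eIf{$P^t\le\bar P$}{
$x^{t+1}=\Pi_\X[x^t-\eta_k\tilde g^t]$, where $\tilde g^t=g^t+\theta_k(g^t-g^{t-1})$\;
$S\gets S+\nm{x^{t+1}-x^t}^2$\;
\lIf{$S\ge E_k$}{$k\gets k+1$ and $S\gets0$}
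}{
$x^{t+1}=\Pi_\X\big[x^t-\frac{D}{G\sqrt t}\,g^t\big]$\;
}
}
\end{algorithm}

\begin{theorem}[Proximal Regret and Constant Individual Regret]\label{thm:main}
Fix $\alpha>0$ and $\bar P\ge G^2$, let $\mu=\frac\alpha{1+\alpha}$, and run Algorithm~\ref{alg} with
\[
\eta_k=\frac{D\sqrt\mu}{9\sqrt{\bar P}}\,2^{-k},\qquad\theta_k=\frac{4k^2}{\sqrt\mu},\qquad E_k=\frac{8D^2}{\sqrt\mu\,k^2}.
\]
\begin{enumerate}
\item For every sequence of losses and every $T\ge2$, we have $\reg^T_{\F_\lsc}\le CD\sqrt{\bar PT/\mu}\,\log^2T$.
\item If $P^T\le\bar P$, then $\reg^T_{\F_\alpha}\le CD\sqrt{\bar P}/\mu^2$.
\item Suppose that all players of a smooth convex game use the algorithm with $\bar P=G^2+22nL^2D^2/\sqrt\mu$. Then the bound of item 2 holds for every player and every $T$. In particular, with $\alpha=1$, every player has
\[
\reg^T_\ext\le\reg^T_{\F_1}\le C\big(GD+\sqrt n\,LD^2\big)\qquad\text{for all }T.
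\]
\end{enumerate}
\end{theorem}

\begin{remark}
In self-play, a single run therefore approaches the coarse correlated equilibria at rate $O(1/T)$ and the proximal correlated equilibria of \cite{CDLWZ} at rate $\tilde O(1/\sqrt T)$.
\end{remark}

Unrestricted optimism does not preserve the guarantee of GD. Recall that OG plays $x^t=\Pi_\X[w^{t-1}-\eta g^{t-1}]$ and updates $w^t=\Pi_\X[w^{t-1}-\eta g^t]$.

\begin{proposition}\label{prop:og}
Run OG on $\X=[-1,1]$ with $w^0=0$ and $0<\eta\le1/4$. There are $1$-Lipschitz linear losses for which $\reg^T_{\F_\lsc}\ge T/3$ whenever $6$ divides $T$.
\end{proposition}
\begin{proof}
Let the gradients repeat the pattern $(-1,-1,-1,1,1,1)$. In each period OG plays $\eta\cdot(-1,2,3,4,1,0)$, except that $x^1=0$. Its loss over each period is nonnegative. Let $f(-1)=0$, $f(1)=3\eta$, and $f=+\infty$ elsewhere. Then $\prox_f(x)=1$ for $x>3\eta/2$, and $\prox_f(x)=-1$ for $x<3\eta/2$. The deviation plays $(-1,1,1,1,-1,-1)$, which has loss $-2$ per period.
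\end{proof}

\subsection{Movement Earns Negative Regret}
Write $s^t=x^{t+1}-x^t$. In a paced round with step size $\eta$, the optimality condition of the projection reads
\begin{equation}\label{eq:proj}
\ip{\tilde g^t}{x^{t+1}-y}\le\tfrac1\eta\ip{x^t-x^{t+1}}{x^{t+1}-y}\qquad\text{for all }y\in\X.
\end{equation}
The point of the next lemma is that the coefficient of the negative term grows with $\theta$.

\begin{lemma}\label{lem:epoch}
Let $f\in\F_\alpha$ and $\mu=\frac\alpha{1+\alpha}$. Over any interval of paced rounds with fixed $\eta$ and fixed $\theta\ge4/\sqrt\mu$,
\[
\sum_t\ip{g^t}{x^t-\prox_f(x^t)}\le\frac{D^2}{2\eta}+\theta GD+\frac{8\theta^3\eta}\mu\sum_t\nm{g^t-g^{t-1}}^2-\frac{\mu\theta}{16\eta}\sum_t\nm{s^t}^2.
\]
\end{lemma}
\begin{proof}
Number the rounds $1,\ldots,\tau$, so that $g^0$ now denotes the preceding gradient. Put $M=M_f$, $q^t=x^t-\prox_f(x^t)=\nabla M(x^t)$ and $\lambda=1/(1+\theta)$. Define the averages
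\[
\bar x^1=x^1,\qquad\bar x^{t+1}=(1-\lambda)\bar x^t+\lambda x^{t+1},\qquad\bar s^0=0,\qquad\bar s^t=\bar x^{t+1}-\bar x^t.
\]
Then $x^t-\bar x^t=\theta\bar s^{t-1}$ and $\bar s^t=(1-\lambda)\bar s^{t-1}+\lambda s^t$. The definition of $\tilde g^t$ gives $g^t=(1-\lambda)g^{t-1}+\lambda\tilde g^t$. Hence the vectors $e^t=-\tilde g^t-s^t/\eta$ and $\bar e^t=-g^t-\bar s^t/\eta$ satisfy
\[
\bar e^t=(1-\lambda)\bar e^{t-1}+\lambda e^t,\qquad\text{that is,}\qquad e^t=\bar e^t+\theta(\bar e^t-\bar e^{t-1}).
\]
By \eqref{eq:proj}, $\ip{e^t}{y-x^{t+1}}\le0$ for all $y\in\X$. We bound the two terms of
\[
\ip{g^t}{q^t}=-\ip{\bar e^t}{q^t}-\tfrac1\eta\ip{\bar s^t}{q^t}.
\]

\emph{The first term.} Let $\Gamma^t=\max_{y\in\X}\ip{\bar e^t}{y-x^{t+1}}\ge0$, so that $\Gamma^0\le GD$. The recursion for $\bar e^t$ gives $\Gamma^t\le(1-\lambda)(\Gamma^{t-1}-\ip{\bar e^{t-1}}{s^t})$. Multiplying by $1+\theta$ and rearranging, we get
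\[
\Gamma^t\le\theta(\Gamma^{t-1}-\Gamma^t)-\theta\ip{\bar e^{t-1}}{s^t}.
\]
Since $\prox_f(x^t)\in\X$, we also have $-\ip{\bar e^t}{q^t}\le\Gamma^t+\ip{\bar e^t}{s^t}$. Now use the identity
\[
\bar e^t-\theta\bar e^{t-1}=\theta^2(\bar e^t-\bar e^{t-1})-(\theta-1)e^t
\]
and the inequality $\ip{e^t}{s^t}\ge0$. They give
\[
-\sum_t\ip{\bar e^t}{q^t}\le\theta GD+\theta^2\sum_t\nm{g^t-g^{t-1}}\,\nm{s^t}-\frac{\theta^2}\eta\sum_t\ip{\bar s^t-\bar s^{t-1}}{s^t}.
\]
We have $s^t=\bar s^t+\theta(\bar s^t-\bar s^{t-1})$ and $\sum_t\ip{\bar s^t-\bar s^{t-1}}{\bar s^t}\ge\frac12\nm{\bar s^\tau}^2\ge0$. So the last sum is at least
\[
\theta\sum_t\nm{\bar s^t-\bar s^{t-1}}^2=\theta\lambda^2\sum_t\nm{s^t-\bar s^{t-1}}^2.
\]
As $\theta\lambda\ge1/2$, it follows that
\begin{equation}\label{eq:first}
-\sum_t\ip{\bar e^t}{q^t}\le\theta GD+\theta^2\sum_t\nm{g^t-g^{t-1}}\,\nm{s^t}-\frac\theta{4\eta}\sum_t\nm{s^t-\bar s^{t-1}}^2.
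\end{equation}

\emph{The second term.} We have $-\bar s^t=\lambda(\bar x^t-x^t)+\lambda(x^t-x^{t+1})$. Apply strong convexity of $M$ to the first part and smoothness to the second (Fact~\ref{fact:moreau}):
\[
-\ip{\bar s^t}{q^t}\le\lambda\big(M(\bar x^t)-M(x^{t+1})\big)-\frac{\lambda\mu\theta^2}2\nm{\bar s^{t-1}}^2+\frac\lambda2\nm{s^t}^2.
\]
By convexity, $\lambda(M(\bar x^t)-M(x^{t+1}))\le M(\bar x^t)-M(\bar x^{t+1})$. Summing and using Fact~\ref{fact:env}, we obtain
\begin{equation}\label{eq:second}
-\frac1\eta\sum_t\ip{\bar s^t}{q^t}\le\frac{D^2}{2\eta}-\frac{\mu\theta}{4\eta}\sum_t\nm{\bar s^{t-1}}^2+\frac1{2\theta\eta}\sum_t\nm{s^t}^2.
\end{equation}

Add \eqref{eq:first} and \eqref{eq:second}. Because $\mu\le1$, the two negative sums together are at most $-\frac{\mu\theta}{8\eta}\sum_t\nm{s^t}^2$. The lemma follows from $\frac1{2\theta}\le\frac{\mu\theta}{32}$ and
\[
\theta^2\nm{g^t-g^{t-1}}\,\nm{s^t}\le\frac{\mu\theta}{32\eta}\nm{s^t}^2+\frac{8\theta^3\eta}\mu\nm{g^t-g^{t-1}}^2.\qedhere
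\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\paragraph{Movement.}
The schedule satisfies $\theta_k\eta_kG\le\frac49k^22^{-k}D\le D/2$. So a step in epoch $k$ has length at most $3\theta_k\eta_kG\le\frac43k^22^{-k}D$. The squared movement in epoch $k$ exceeds $E_k$ by at most the square of one step. Since $\sum_kk^{-2}<1.65$ and $\sum_kk^44^{-k}<4.7$, we have for \emph{every} sequence of losses
\begin{equation}\label{eq:movement}
\sum_{t\text{ paced}}\nm{s^t}^2\le\sum_{k\ge1}\Big(E_k+\tfrac{16}9k^44^{-k}D^2\Big)\le\frac{22D^2}{\sqrt\mu}.
\end{equation}

\paragraph{Item 2.}
All $T$ rounds are paced, and we apply Lemma~\ref{lem:epoch} to each epoch. In epoch $k$, the first two terms of the bound add up to at most $D^2/\eta_k$. If the epoch is completed, its negative term is at most
\[
-\frac{\mu\theta_kE_k}{16\eta_k}=-\frac{2D^2}{\eta_k}=-\frac{D^2}{\eta_{k+1}}.
\]
This cancels the first two terms for epoch $k+1$. Therefore
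\[
\reg^T_{\F_\alpha}\le\frac{D^2}{\eta_1}+\frac{8\bar P}\mu\max_k\theta_k^3\eta_k\le\frac{CD\sqrt{\bar P}}{\mu^2}.
\]

\paragraph{Item 3.}
Suppose that the rounds before $t$ are paced for all players. Then \eqref{eq:variation} and \eqref{eq:movement} give $P_i^t\le\bar P$ for every $i$, so round $t$ is paced as well. By induction, item 2 applies at every horizon.

\paragraph{Item 1.}
Let $f\in\F_\lsc$. For a round $t$ of epoch $k$, put $y=\prox_f(x^t)$. Then
\begin{align*}
\ip{g^t}{x^t-y}&=\ip{\tilde g^t}{x^{t+1}-y}-\ip{g^t}{s^t}-\theta_k\ip{g^t-g^{t-1}}{x^{t+1}-y}\\
&\le\frac{M_f(x^t)-M_f(x^{t+1})}{\eta_k}+G\nm{s^t}+\theta_kD\nm{g^t-g^{t-1}}.
\end{align*}
Here we used Fact~\ref{fact:env} and the fact that the right side of \eqref{eq:proj} is at most $\frac1{2\eta_k}(\nm{x^t-y}^2-\nm{x^{t+1}-y}^2)$. Let $K$ be the last epoch used by round $T$. By Cauchy--Schwarz and \eqref{eq:movement}, the paced rounds contribute at most
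\begin{equation}\label{eq:adv}
\frac{D^2}{2\eta_K}+GD\sqrt{22T/\sqrt\mu}+\theta_KD\sqrt{\bar PT}.
\end{equation}
If epoch $k$ is completed by round $T$, then
\[
\frac{8D^2}{k^2}\le E_k\le2\eta_k^2\big(G^2T+\theta_k^2\bar P\big)\le\frac{2D^2}{81}4^{-k}(T+16k^4).
\]
So $4^k\le k^2T+k^6$, which gives $K\le C\log T$ and $2^K\le C\sqrt T\log T$. Thus \eqref{eq:adv} is at most $CD\sqrt{\bar PT/\mu}\log^2T$. The remaining rounds run GD with step sizes $D/(G\sqrt t)$, and they contribute at most $\frac32GD\sqrt T$ by \cite[Theorem 1]{CDLWZ}. \qed

\section{The Limits of Faster Convergence in Games}
By \emph{dynamics} we mean any rule, possibly randomized, that chooses the profile $x^t$ from the earlier profiles and the earlier gradients $\nabla_{x_i}\ell_i$ of \emph{all} players. The rule may know $T$ and the strategy sets. Uncoupled learning algorithms are a special case.

\begin{theorem}[Lower Bounds for All Dynamics]\label{thm:lower}
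Let $T\ge2$ and $R_\ext,R_\cvx,R_\lsc\ge1$. Suppose that some dynamics guarantee
\[
\E\,\reg^T_\ext\le R_\ext,\qquad\E\,\reg^T_{\F_\cvx}\le R_\cvx,\qquad\E\,\reg^T_{\F_\lsc}\le R_\lsc
\]
to every player of every three-player smooth convex game with $G=L=D=1$ and dimension at most $CT\log^2T$. Then
\[
R_\ext R_\cvx\ge\frac{c\sqrt T}{\log T}\qquad\text{and}\qquad R_\lsc R_\cvx^2\ge\frac{cT}{\log^2T}.
\]
In particular, $R_\cvx\ge c\,T^{1/4}/\log^{1/2}T$ and $R_\lsc\ge c\,T^{1/3}/\log^{2/3}T$.
\end{theorem}

\begin{remark}
This closes the route to constant regret suggested in \cite[Remark 7]{CDLWZ}. Suppose that an algorithm satisfied $\reg^T_{\F_\cvx}\le A+BP^T-3B\sum_{t<T}\nm{x^{t+1}-x^t}^2$, with $A,B\ge0$ independent of $T$ and of the dimension. These regrets are nonnegative, so summing over three players and using \eqref{eq:variation} would bound each by $3A+3B$. This contradicts the theorem.
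\end{remark}

The first inequality of Theorem~\ref{thm:lower} is tight over its whole range, up to logarithmic factors.

\begin{theorem}[Matching Trade-off]\label{thm:tradeoff}
Let $T\ge2$ and $1\le R\le T^{1/4}$. Suppose that all players of a smooth convex game use Algorithm~\ref{alg} with $\eta_k=\frac D{RG}2^{1-k}$, $\theta_k=1$, $E_k=4R^2D^2$ and $\bar P=\infty$. Then every player has
\[
\reg^T_\ext=O(R\log T)\qquad\text{and}\qquad\reg^T_{\F_\cvx}=O\big(\sqrt T/R+R\log T\big).
\]
The constants depend only on $n,G,L,D$.
\end{theorem}

\subsection{The Hard Games}
Players 1 and 2 each keep a \emph{record} of how many hidden directions they have found. Each coordinate of a record has scale $N^{-1/2}$. A \emph{relay} $p_1,\ldots,p_K$ copies the position at which the record ends, doubling the scale at each stage. When the last stage points along the $j$th direction, it reveals the next one. On its way there it sweeps past $m$ hidden signs, which players 1 and 3 must guess.

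\paragraph{Parameters.}
Let $K$ be odd with $N=4^K\le T$. Put
\[
\delta_k=2^{k-K},\qquad m=\lceil4096T/N\rceil,\qquad\rho=(Nm)^{-1/2},\qquad\I=[N-1]\times[m].
\]
Thus $\delta_0=N^{-1/2}$ and $\delta_K=1$. Let $d=\lceil C_0N\log T\rceil$ for a large absolute constant $C_0$. Draw a uniformly random orthonormal system $u_1,\ldots,u_N\in\R^d$ and independent uniform signs $\sigma\in\{\pm1\}^\I$. Set $u_0=u_{N+1}=0$, and write $v[j]=\ip{u_j}v$.

\paragraph{Strategies.}
The records $a,b\in\R^d$ have norm at most $3\sqrt N$. The relay variables $p_1,\ldots,p_K\in\R^d$ have norm at most $1$. The guesses $y,z\in\R^\I$ satisfy $\nm y_\infty\le\rho$, $\nm z_\infty\le1/m$ and $\nm z\le1$. The strategies are
\[
x_1=\big(\delta_0a,\ (\delta_kp_k)_{k\text{ odd}},\ z\big),\qquad x_2=\big(\delta_0b,\ (\delta_kp_k)_{k\text{ even}}\big),\qquad x_3=y,
\]
where $1\le k\le K$. The strategy sets have diameter $O(1)$ and dimension $O(T\log^2T)$. They do not depend on $u$ or $\sigma$.

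\paragraph{Losses.}
Fix a nondecreasing $C^2$ function that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and is positive on $(0,1)$. For an open interval $I$, let $\varsigma_I$ be this function rescaled to rise across $I$. Put $\chi=\varsigma_{(1/8,1/4)}$ and $\zeta=\varsigma_{(1/4,1/2)}$. Split $(1/16,1/8)$ into $m$ equal open intervals $I_1,\ldots,I_m$, and put $h_l=\varsigma_{I_l}/m$.

Let $H(v)=\frac12-v$ for $v\le0$, and $H(v)=\frac12(1-v)_+^2$ for $v\ge0$. This function is convex and non-increasing, and $H'$ is bounded and Lipschitz. Define
\begin{gather*}
\omega(r)=\sum_{j=1}^N\big(\zeta(r[j])-\zeta(r[j+1])\big)u_j,\qquad\pi(r)=\frac{\omega(r)}{\sqrt{1+\nm{\omega(r)}^2}},\qquad p_0=\pi(b),\\
A_j=\mathbf 1_{j=1}+\chi(b[j])+\chi(b[j+1]),\qquad B_j=\chi(a[j])+\chi(p_K[j-1]),\qquad\nu_{j,l}=\sigma_{j,l}\,h_l(p_K[j]).
\end{gather*}
For a small absolute constant $\beta>0$, the losses are
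\begin{align*}
\ell_1&=\delta_0^2\sum_{j=1}^NA_jH(a[j])+\sum_{k\text{ odd}}\frac{\delta_k^2}2\nm{p_k-p_{k-1}}^2+\frac\beta2\nm{z-\nu}^2,\\
\ell_2&=\delta_0^2\sum_{j=1}^NB_jH(b[j])+\sum_{k\text{ even}}\frac{\delta_k^2}2\nm{p_k-p_{k-1}}^2,\qquad\qquad\ell_3=-\ip y\nu.
\end{align*}
The weights $A_j$ depend only on player 2, and the weights $B_j$ only on player 1. In each relay term, $p_{k-1}$ is determined by the opponent.

\begin{lemma}\label{lem:regular}
For a suitable $\beta$, each $\ell_i$ is convex in $x_i$. Its values, its gradient, and the Lipschitz constant of $\nabla_{x_i}\ell_i$ are bounded by an absolute constant. Moreover, $\frac\beta2\nm{z-\nu}^2$ is $\frac1{40}$-Lipschitz in $p_K$.
\end{lemma}
\begin{proof}
\emph{Record terms.} The gradient of $\ell_1$ with respect to $\delta_0a$ is $\delta_0\sum_jA_jH'(a[j])u_j$. It has norm at most $3$. It is $C\delta_0$-Lipschitz in $(a,b)$, and so $C$-Lipschitz in the strategies. Since $\sum_jH(a[j])^2\le CN$, the value of the term and its gradient in $x_2$ are also bounded. The term for $b$ is handled in the same way.

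\emph{Relay terms.} The $k$th term equals $\frac12\nm{\delta_kp_k-2\delta_{k-1}p_{k-1}}^2$, and $\sum_k\delta_k^2\le2$. The map $\omega$ acts through neighboring coordinates, so its first two derivatives have bounded operator norm. The same holds for $v\mapsto v/\sqrt{1+\nm v^2}$. Hence an absolute constant $\Lambda\ge1$ bounds $\nm{D\pi}$ and $\nm{D^2\pi}$. In particular, $\delta_0p_0$ is a $\Lambda$-Lipschitz function of $\delta_0b$.

\emph{Guessing terms.} At most $256$ indices $j$ have $p_K[j]>1/16$. So $\nu$ has at most $256m$ nonzero entries, and $\nm\nu\le16/\sqrt m\le1/4$. We have $|h_l'|\le C$ and $|h_l''|\le Cm$, and both derivatives vanish outside $I_l$. Thus $\nu$ is $C$-Lipschitz in $p_K$, which handles $\ell_3$. The second derivative of $\frac12\nm{z-\nu}^2$ in a direction $(\dot p,\dot z)$ is
\[
\nm{\dot z-D\nu\,\dot p}^2-\sum_{j,l}(z-\nu)_{j,l}\,\sigma_{j,l}\,h_l''(p_K[j])\,\dot p[j]^2.
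\]
Since $\nm{z-\nu}_\infty\le2/m$, the last sum is at most $C\nm{\dot p}^2$ in absolute value. For small $\beta$, the last relay term therefore keeps $\ell_1$ convex, and the final claim holds too.
\end{proof}

Rescaling the strategies and losses by absolute constants, and shifting the losses, gives $G=L=D=1$ and values in $[0,1]$. This preserves our classes of deviations and changes regrets by a constant factor. We work with the game as defined.

\subsection{Proof of Theorem~\ref{thm:lower}}
We first show that an unfinished record is costly at every profile.

\begin{lemma}\label{lem:unfinished}
There are proximal operators $\phi_1,\phi_2$ of convex functions such that every profile with $a[N]\le1/16$ satisfies
\[
\sum_{i=1}^2\big(\ell_i(x)-\ell_i(\phi_i(x_i),x_{-i})\big)\ge\frac c{NK}.
\]
\end{lemma}
\begin{proof}
\emph{The deviations.} Let $\gamma=1/(100\Lambda^2K)$ and $r^*=2\sum_ju_j$. Fix a convex $C^2$ function $\varphi$ on $\R^d$ with $\nabla^2\varphi\preceq I$ and $\nm{\nabla\varphi}\le3$ that equals $\frac12\nm v^2$ for $\nm v\le2$. For a player with record $r\in\{a,b\}$, let
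\[
W=\tfrac14\nm{r-r^*}^2+\gamma\sum_k\varphi(p_k-\pi(r)),
\]
where $k$ runs over that player's relay stages. The second derivative of $W$ in a direction $(\dot r,(\dot p_k))$ is at least $(\frac12-3\gamma K\Lambda)\nm{\dot r}^2\ge0$. It is at most
\[
\big(\tfrac12+2\gamma K\Lambda^2+3\gamma K\Lambda\big)\nm{\dot r}^2+2\gamma\sum_k\nm{\dot p_k}^2\le\nm{\dot r}^2+\sum_k\nm{\dot p_k}^2.
\]
Since $\delta_k\ge\delta_0$, the function $M=\delta_0^2W$ of $x_i$ is convex with $1$-Lipschitz gradient on the whole space. Put $e_k=p_k-\pi(r)$. On $\X_i$, the map $\phi_i=\mathrm{Id}-\nabla M$ leaves $z$ unchanged and acts by
\[
p_k\mapsto p_k-\gamma4^{-k}e_k,\qquad r\mapsto r'=\tfrac12(r+r^*)+\xi,\qquad\text{where }\nm\xi\le2\gamma K\Lambda\le\tfrac1{50}.
\]
The new $p_k$ is a convex combination of $p_k$ and $\pi(r)$, and $\nm{r'}\le3\sqrt N$. So $\phi_i$ maps $\X_i$ into itself, and Fact~\ref{fact:moreau} applies.

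\emph{The gains.} We have $r'[j]\ge\frac12r[j]+\frac{49}{50}$ for all $j\in[N]$. Hence $H(r'[j])\le H(r[j])$ for all $j$. If $r[j]<1/2$, then $r'[j]\ge r[j]+\frac12$, so by convexity $H$ drops by at least $H(\frac12)-H(1)=\frac18$. The $k$th relay term decreases by exactly
\begin{equation}\label{eq:relay}
\gamma\delta_0^2\Big(\ip{p_k-p_{k-1}}{e_k}-\tfrac\gamma24^{-k}\nm{e_k}^2\Big),
\end{equation}
which is at least $-5\gamma\delta_0^2$. The variable $p_K$ moves by at most $2\gamma\delta_0^2$, so the guessing term increases by at most $\gamma\delta_0^2/20$.

\emph{Case 1: some $j$ has $A_j\ge1$ and $a[j]<\frac12$, or has $B_j\ge1$ and $b[j]<\frac12$.} Then the total gain is at least
\[
\delta_0^2\Big(\frac18-5\gamma K-\frac\gamma{20}\Big)\ge\frac{\gamma\delta_0^2}{20}.
\]

\emph{Case 2: there is no such $j$.} Then $b[j]\ge\frac14$ implies $a[j]\ge\frac12$, and $a[j]\ge\frac14$ implies $b[j]\ge\frac12$. So each index is either \emph{on}, with both coordinates at least $\frac12$, or \emph{off}, with both below $\frac14$. By the definition of $A_j$, index $1$ is on, and $j$ is on whenever $j+1$ is. Index $N$ is off by assumption. Thus the indices that are on are $1,\ldots,j$ for some $j<N$, and
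\[
\pi(a)=\pi(b)=u_j/\sqrt2.
\]
Since $j+1$ is off, we have $B_{j+1}<1$. Hence $p_K[j]<\frac14$, and $\nm{e_K}^2\ge(\frac1{\sqrt2}-\frac14)^2>\frac15$.

Put $e_0=0$. Then $p_k-p_{k-1}=e_k-e_{k-1}$ for all $k$. With $V=\sum_k\nm{e_k-e_{k-1}}^2$, we have
\[
\sum_k\ip{e_k-e_{k-1}}{e_k}=\tfrac12\nm{e_K}^2+\tfrac12V\qquad\text{and}\qquad\sum_k4^{-k}\nm{e_k}^2\le\sum_kk4^{-k}V\le V.
\]
So the terms \eqref{eq:relay} add up to at least $\gamma\delta_0^2/10$. The total gain is again at least $\gamma\delta_0^2/20=c/(NK)$.
\end{proof}

Say that \emph{gate $j$ opens} if $p_K^t[j]>1/8$ in some round $t\le T$. Let $\mathcal O$ be the event that all of the gates $1,\ldots,N-1$ open. Probabilities are over $u$, $\sigma$ and the randomness of the dynamics.

\begin{lemma}\label{lem:gates}
With probability at least $3/4$, either $\mathcal O$ occurs or $a^t[N]\le1/16$ for all $t\le T$.
\end{lemma}
\begin{proof}
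For $j<N$, let \emph{run $j$} be the run of the dynamics, with the same randomness, when $u_{j+1},\ldots,u_N$ are replaced by $0$ in the losses. Condition on this randomness, on $\sigma$ and on $u_1,\ldots,u_j$. Then run $j$ is fixed, while each $u_{j'}$ with $j'>j$ is uniform on the unit sphere of a subspace of dimension at least $d-N$. The standard bound on spherical caps gives, for any fixed $v$ with $\nm v\le3\sqrt N$,
\[
\Pr\big(|v[j']|>\tfrac1{16}\big)\le2\exp\Big(-\frac{d-N}{2\cdot48^2N}\Big).
\]
Take a union bound over at most $3N^2T$ events. For large $C_0$, with probability at least $3/4$, every profile of every run $j$ satisfies
\begin{equation}\label{eq:hidden}
|a[j']|,\ |b[j']|,\ |p_K[j']|\le\tfrac1{16}\qquad\text{for all }j'>j.
\end{equation}
Assume this, and suppose that gate $j$ does not open in the true run. Consider a profile that satisfies \eqref{eq:hidden} and $p_K[j]\le1/8$. For $j'>j$, the weights $A_{j'}$ and $B_{j'}$ vanish there. So do $\chi$, $\zeta$, $h_l$ and $h_l'$ at the coordinates in \eqref{eq:hidden}. The feedback at this profile is therefore the same in both games. By induction on $t$, the true run equals run $j$, and \eqref{eq:hidden} gives $a^t[N]\le1/16$ for all $t$.
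\end{proof}

It remains to show that opening the gates is costly too.

\begin{lemma}\label{lem:guess}
Suppose that $\Pr(\mathcal O)\ge1/2$. Then player 3 has $\E\,\reg^T_\ext\ge cN/\sqrt T$, and player 1 has $\E\,\reg^T_{\F_\lsc}\ge cN^2/T$.
\end{lemma}
\begin{proof}
\emph{Wrong guesses.} Call $\iota=(j,l)\in\I$ \emph{active} in a round if $h_l(p_K[j])>0$. Let $\tau_\iota$ be the first such round. The feedback before round $\tau_\iota$ does not involve $\sigma_\iota$. So flipping $\sigma_\iota$ changes neither $\tau_\iota$ nor the profile played in that round. Given $\tau_\iota\le T$, each of the events $\sigma_\iota y_\iota^{\tau_\iota}\le0$ and $\sigma_\iota z_\iota^{\tau_\iota}\le0$ thus has probability at least $1/2$. On $\mathcal O$, we have $\tau_\iota\le T$ for all $\iota$.

Let $J$ be the set of pairs $(j,l)$ such that $p_K^t[j]\notin I_l$ for all $t\le T$. Each round excludes at most $256$ pairs, so $|\I\setminus J|\le256T\le Nm/16$. Whenever a pair $\iota\in J$ is active, $\nu_\iota=\sigma_\iota/m$.

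Let $Y$ count the $\iota\in J$ with $\tau_\iota\le T$ and $\sigma_\iota y_\iota^{\tau_\iota}\le0$. Define $Z$ in the same way from $z$. Counting over all of $\I$ and then subtracting $|\I\setminus J|$, we get
\[
\E Y,\ \E Z\ \ge\ \frac14(N-1)m-\frac{Nm}{16}\ \ge\ \frac{Nm}8.
\]

\emph{Player 3.} In each round, the constant deviation $\rho\sigma$ gains $\sum_\iota|\nu_\iota|(\rho-\sigma_\iota y_\iota)$. All terms are nonnegative, so the regret is at least $Y\rho/m$. Its expectation is at least $N\rho/8\ge cN/\sqrt T$.

\emph{Player 1.} For an absolute constant $0<\kappa\le1/2$, define on $\X_1$
\[
M=\kappa\Big(\sum_{(j,l)\in J}\frac m2\,h_l(p_K[j])\big(z_{j,l}-\sigma_{j,l}/m\big)^2+\frac12\big(\nm z-\tfrac12\big)_+^2\Big).
\]
We have $|z_{j,l}-\sigma_{j,l}/m|\le2/m$, and for each $j$ at most one $h_l$ has a nonzero derivative at $p_K[j]$. Hence $\nabla M$ is $C\kappa$-Lipschitz on $\X_1$. Choose $\kappa$ so that it is $1$-Lipschitz.

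By the definition of $J$, the gradient of $M$ in $p_K$ vanishes at every played point. At such a point, $\mathrm{Id}-\nabla M$ changes only $z$, and it maps $z$ to
\[
z'=z-\kappa(w+\lambda z).
\]
Here $w$ is the restriction of $z-\nu$ to the active pairs in $J$. The scalar $\lambda\in[0,\frac12]$ is $0$ if $\nm z\le\frac12$, and is $1-\frac1{2\nm z}$ otherwise. Each $z'_\iota$ is a convex combination of $z_\iota$, $\nu_\iota$ and $0$, so $\nm{z'}_\infty\le1/m$. Also $\nm w\le32/\sqrt m\le\frac12$, so
\[
\nm{z'}\le\nm z-\kappa\big(\nm z-\tfrac12\big)_+ +\frac\kappa2\le1.
\]
Thus $\hat x^t=x_1^t-\nabla M(x_1^t)$ lies in $\X_1$.

These points come from a proximal operator. Indeed, define the continuous function
\[
f(v)=\max_{x\in\X_1}\Big\{M(x)-\tfrac12\nm{x-v}^2\Big\}.
\]
Then $f(v)+\frac12\nm{v-x_1^t}^2\ge M(x_1^t)$ for all $v$. Equality holds at $v=\hat x^t$, because the maximized function is then concave with zero gradient at $x_1^t$. So we may take $\prox_f(x_1^t)=\hat x^t$.

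Finally, $\ip{z-\nu}w=\nm w^2$. If $\lambda>0$, then $\nm\nu\le\frac14\le\frac12\nm z$, and so $\ip{z-\nu}z\ge\frac12\nm z^2$. The deviation therefore gains at least
\[
\beta\Big(\kappa\nm w^2+\frac{\kappa\lambda}2\nm z^2-\kappa^2\big(\nm w^2+\lambda^2\nm z^2\big)\Big)\ge\frac{\beta\kappa}2\nm w^2
\]
in each round. Each pair counted by $Z$ contributes at least $1/m^2$ to $\nm w^2$ in round $\tau_\iota$. So the regret is at least $\beta\kappa Z/(2m^2)$, and its expectation is at least $cN/m\ge cN^2/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $\Pr(\mathcal O)<1/2$. By Lemma~\ref{lem:gates}, with probability at least $1/4$, Lemma~\ref{lem:unfinished} applies in every round. Proximal regret for $\F_\cvx$ is always nonnegative, so $R_\cvx\ge cT/(NK)$. If instead $\Pr(\mathcal O)\ge1/2$, Lemma~\ref{lem:guess} applies. Hence there is an absolute $c_0\in(0,1]$ such that, for every $N=4^K\le T$ with $K$ odd,
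\[
\text{either}\quad R_\cvx\ge\frac{c_0T}{N\log T},\qquad\text{or}\quad R_\ext\ge\frac{c_0N}{\sqrt T}\ \text{ and }\ R_\lsc\ge\frac{c_0N^2}T.
\]
Let $N^*=c_0T/(2R_\cvx\log T)\le T$. If $N^*<4$, both product bounds follow from $R_\ext,R_\lsc\ge1$. Otherwise, choose an admissible $N\in(N^*/16,N^*]$. The first alternative fails for this $N$, and the second gives both product bounds.

For the last two claims, note that $R_\cvx$ is also a valid choice of $R_\ext$, and $R_\lsc$ is a valid choice of $R_\cvx$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tradeoff}}
Fix a player and $f\in\F_\cvx$. Put $M=M_f$ and $q^t=\nabla M(x^t)$. Let $\gamma_t$ be the step size in round $t$, and let $K$ be the epoch of round $T$. Since $M$ is convex with $1$-Lipschitz gradient,
\[
B_t:=M(x^t)-M(x^{t+1})-\ip{q^{t+1}}{x^t-x^{t+1}}\ge\tfrac12\nm{q^{t+1}-q^t}^2.
\]
Taking $y=\prox_f(x^{t+1})$ in \eqref{eq:proj} gives $\ip{\tilde g^t}{q^{t+1}}\le(M(x^t)-M(x^{t+1})-B_t)/\gamma_t$. As $\tilde g^t=2g^t-g^{t-1}$, we have the identity
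\[
\ip{g^t}{q^t}=\ip{\tilde g^t}{q^{t+1}}-\ip{g^t-g^{t-1}}{q^{t+1}-q^t}+\big(\ip{g^{t-1}}{q^t}-\ip{g^t}{q^{t+1}}\big).
\]
The middle term is at most $\gamma_t\nm{g^t-g^{t-1}}^2+B_t/(2\gamma_t)$, and the last term telescopes. With Fact~\ref{fact:env}, this gives
\begin{equation}\label{eq:unit}
\sum_{t=1}^T\ip{g^t}{q^t}\le GD+\frac{D^2}{2\eta_K}+\eta_1P^T-\sum_{t=1}^T\frac{B_t}{2\gamma_t}.
\end{equation}
If $K\ge2$, then epoch $K-1$ was completed, so $4R^2D^2\le9\eta_{K-1}^2G^2T$. In all cases we obtain
\[
\frac1{\eta_K}\le\max\Big\{\frac{RG}D,\ \frac{3G\sqrt T}{RD}\Big\}\qquad\text{and}\qquad K\le C\log T.
\]
Each epoch has squared movement at most $5R^2D^2$. Applying this to all players in \eqref{eq:variation} gives $\eta_1P^T=O(R\log T)$. The bound for $\F_\cvx$ now follows from \eqref{eq:unit}.

For external regret, $f$ is the indicator of a point, and $B_t=\frac12\nm{s^t}^2$. If $K\ge2$, the last sum in \eqref{eq:unit} is at least $E_{K-1}/(4\eta_{K-1})\ge D^2/(2\eta_K)$. If $K=1$, then $D^2/(2\eta_K)=RGD/2$. In both cases the regret is $O(R\log T)$. \qed

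\end{document}
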